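# Optimal private learning of Gaussian mixtures and Yatracos classes by pruned Gibbs posteriors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that mixtures of $k$ arbitrary Gaussians in $\mathbb R^d$ can be learned to total variation error $\alpha$, under $(\varepsilon,\delta)$-differential privacy, from
$$\widetilde O\Big(\frac{kd^2}{\alpha^2}+\frac{kd^2}{\alpha\varepsilon}+\frac{k\log(1/\delta)}{\alpha\varepsilon}\Big)$$
samples. This matches the lower bound of Ashtiani, Majid and Narayanan for all $k\ge2$ and $d\ge1$, up to logarithmic factors. The learner is proper and 3-agnostic, and it tolerates an unknown number of adversarial corruptions. We also show that every class of densities whose Yatracos sets have VC dimension $D$ is privately learnable from $O(D/\alpha^2+D\log(D/\delta)/(\alpha\varepsilon))$ samples. This is optimal up to constants for small $\delta$, and the best previous general bound was quadratic in $D$. Both results use a Gibbs posterior with an improper prior, restricted to solutions that have no useless part.

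## 1. Introduction

Two datasets of size $n$ are *neighbours* if they differ in one entry. An algorithm $\mathsf A$ is $(\varepsilon,\delta)$-differentially private (DP) if
$$\Pr[\mathsf A(X)\in E]\le e^\varepsilon\Pr[\mathsf A(X')\in E]+\delta$$
for all neighbours $X,X'$ and all events $E$.

Let $\mathcal F$ be a class of densities and $P$ an arbitrary distribution. Put
$$\mathrm{opt}=\inf_{f\in\mathcal F}\mathrm{TV}(P,f).$$
A sample $Y\sim P^n$ is drawn. An adversary sees $Y$, replaces at most $m$ entries, and gives the resulting dataset $X$ to the learner. The learner knows neither $m$ nor $\mathrm{opt}$. The *realizable* case is $m=\mathrm{opt}=0$. Privacy is required for all datasets.

Throughout, $\varepsilon\in(0,1]$ and $\alpha,\beta,\delta\in(0,1/2]$. Gaussians are nondegenerate but otherwise unrestricted. The letter $C$ denotes a large absolute constant that may change between occurrences.

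### 1.1 Best previous results

**Gaussian mixtures.** Without privacy, the sample complexity is $\widetilde\Theta(kd^2/\alpha^2)$ [6]. Afzali, Ashtiani and Liaw [3] gave the first private learner for unrestricted mixtures. The best bound known to us is that of Ashtiani, Majid and Narayanan [7, Theorem 1.4], for the realizable case:
$$\widetilde O\Big(\frac{kd^2}{\alpha^2}+\frac{kd^2+k^{1.5}d^{1.75}\log^{0.5}(1/\delta)+k^{1.5}\log^{1.5}(1/\delta)}{\alpha\varepsilon}+\frac{k^2d}{\alpha}\Big).$$
They also proved a lower bound [7, Theorem 1.6]. For $k\ge2$, $d\ge1$, sufficiently small $\alpha,\varepsilon$, and $\delta\le(\alpha\varepsilon/d)^{C}$, success probability $2/3$ requires
$$\widetilde\Omega\Big(\frac{kd^2}{\alpha^2}+\frac{kd^2}{\alpha\varepsilon}+\frac{k\log(1/\delta)}{\alpha\varepsilon}\Big)\tag{1}$$
samples. They matched (1) for $d=1$ and for $d\ge k^2\log^2(1/\delta)$. The general case remained open: even for $d=2$, their upper bound is quadratic in $k$.

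In the agnostic case, the best bound known to us is $\widetilde O(k^2d^4\log(1/\delta)/(\alpha^2\varepsilon))$ samples for error $21\,\mathrm{opt}+\alpha$ [4]. For axis-aligned components, [1] gives $\widetilde O(k^2d\log^{3/2}(1/\delta)/(\alpha^2\varepsilon))$ in the realizable case.

**General classes.** The *Yatracos dimension* $D$ of $\mathcal F$ is the VC dimension of the sets $\{f>h\}$, $f,h\in\mathcal F$. Without privacy, $O(D/\alpha^2)$ samples suffice [15]. The private methods of Bun, Kamath, Steinke and Wu [11] also require a finite or locally small cover, which need not exist.

Afzali et al. [2] recently proved that every learnable class is privately learnable. Their agnostic reduction squares the sample complexity. For Yatracos dimension $D$ it gives $O(D^2\log(1/(\alpha\delta))/(\alpha^4\varepsilon))$.

### 1.2 New results

**Theorem 1.** Let $\mathcal F$ be the class of mixtures of at most $k$ Gaussians in $\mathbb R^d$. Suppose
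$$n\ge C\left(\frac{kd^2\log(k/\alpha)+\log(1/\beta)}{\alpha^2}+\frac{kd^2\log(kd/\alpha)+k\log(1/\delta)+\log(1/\beta)}{\alpha\varepsilon}\right).$$
There is an $(\varepsilon,\delta)$-DP algorithm that outputs $\hat f\in\mathcal F$ such that, with probability at least $1-\beta$,
$$\mathrm{TV}(\hat f,P)\le3\,\mathrm{opt}+2m/n+\alpha .$$
For mixtures of axis-aligned Gaussians, the same holds with $d^2$ replaced by $d$.

Together with (1), this determines the sample complexity of privately learning Gaussian mixtures up to logarithmic factors.

**Theorem 2.** Let $\mathcal F$ be a class of densities with respect to a $\sigma$-finite measure on a standard Borel space, with Yatracos dimension at most $D$, where $D\ge1$. Let $\zeta\in(0,1]$ and $H=D+\log(1/\beta)$. Suppose
$$n\ge C\left(\frac H{\alpha^2}+\frac{H\log(H/(\zeta\delta))}{\zeta^2\alpha\varepsilon}\right).$$
There is an $(\varepsilon,\delta)$-DP algorithm that outputs $\hat f\in\mathcal F$ such that, with probability at least $1-\beta$,
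$$\mathrm{TV}(\hat f,P)\le(3+\zeta)\,\mathrm{opt}+(2+\zeta)\,m/n+\alpha .$$

For example, Theorem 2 covers every $p$-parameter exponential family, with $D\le p+1$. It also covers densities on $\mathbb R$ with $t$ polynomial pieces of degree at most $s$, with $D=O(t(s+1))$. No bound on the parameters or the support is needed.

**Proposition 3.** Let $D\ge2$ and $\alpha\le1/4$. The distributions with at most $D$ support points in a countably infinite set have Yatracos dimension at most $D$. Learning them to error $\alpha$ with probability $2/3$ under $(\varepsilon,\delta)$-DP requires, even in the realizable case,
$$n\ge\frac{D-1}{24\,\alpha\varepsilon}\log\Big(1+\frac{\varepsilon}{6\delta}\Big).$$

The classical lower bound $\Omega(D/\alpha^2)$ for small $\alpha$ also applies to this class. Hence, for $\delta\le(\varepsilon/D)^2$, the worst-case private sample complexity over classes of Yatracos dimension at most $D$ is
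$$\Theta\Big(\frac D{\alpha^2}+\frac{D\log(1/\delta)}{\alpha\varepsilon}\Big).$$

As in [2, 3, 4, 7], these are results on sample complexity. We do not claim computational efficiency.

### 1.3 The idea and its sources

We start from the argument of Castillo, Egels, Lazzarini and Szabó [12] for robust Gaussian process regression. If each observation has bounded influence on a loss, then replacing $m$ observations changes the generalized posterior by a factor at most exponential in $m$. A lower bound on the prior mass near the truth then gives contraction under adversarial contamination, with no knowledge of $m$. For $m=1$, the same stability is the privacy of the exponential mechanism [18].

The obstacle is the prior mass condition. Our classes contain infinitely many well-separated distributions, so no probability measure gives uniformly positive mass to their neighbourhoods.

We therefore describe a density by a finite set $S$ of *atoms* and use the improper prior $\lambda^{|S|}$. We keep only the sets that have smaller loss than all their proper subsets. A bounded-search-tree count, as in parameterized complexity, shows that these sets have total prior mass at most 2. The same count shows that the sets which a neighbouring dataset could discard have posterior mass at most $\delta/2$. Each atom is paid for once, and there is no composition over mixture components.

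Exponential mechanisms with data-dependent support appear in [8, 10, 17]. The new ingredients here are the pruning rule and the losses to which it applies.

### 1.4 Standard facts

We use the Laplace mechanism, basic composition, post-processing and group privacy [16]. We also use two facts from VC theory [15, Chapters 2–4].

**(F1)** Let $\mathcal A$ be a countable class of VC dimension at most $D$, where $D\ge1$. Let $Q_n$ be the empirical measure of $n$ independent draws from $Q$. With probability at least $1-\beta$,
$$\sup_{A\in\mathcal A}|Q_n(A)-Q(A)|\le C\sqrt{(D+\log(1/\beta))/n}.$$

**(F2)** Let $V$ be a vector space of real functions on a set of $T$ points, with $\dim V\le p\le T$. Then there are at most $(eT/p)^p$ sets of the form $\{v\ge0\}$ with $v\in V$.

In both theorems we may replace $\mathcal F$ by a countable subclass that is dense in total variation. This preserves $\mathrm{opt}$ and does not increase the Yatracos dimension. All suprema are then over countable sets. Ties are broken by fixed enumerations.

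## 2. The pruned Gibbs posterior

Let $U$ be a countable set of atoms. Let $\mathcal I$ be a nonempty family of finite subsets of $U$ that is closed under taking subsets. Neither depends on the data. For each dataset $X$, let $L_X:\mathcal I\to\mathbb R$ be bounded below. Let $B\ge1$, and assume:

**(A1) Bounded influence.** For all neighbours $X,X'$ and all $S\in\mathcal I$, we have $|L_X(S)-L_{X'}(S)|\le1$.

**(A2) Bounded branching.** For every $X$ and $T\in\mathcal I$ there is a set $W_X(T)\subseteq U$ of size at most $B$ with the following property. If $T\subseteq S\in\mathcal I$ and $L_X(S)<L_X(T)$, then $S\setminus T$ meets $W_X(T)$.

The set $W_X(T)$ may depend on $X$ in any way.

Call $S\in\mathcal I$ *minimal for $X$* if $L_X(S)<L_X(T)$ for every $T\subsetneq S$. Let $\mathcal M_X$ be the family of these sets. It contains $\varnothing$. Define
$$\lambda=\frac{\delta}{8B},\qquad w_X(S)=\lambda^{|S|}e^{-\varepsilon L_X(S)/2},\qquad Z_X=\sum_{S\in\mathcal M_X}w_X(S).$$
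The *pruned posterior* $G_X$ gives probability $w_X(S)/Z_X$ to each $S\in\mathcal M_X$.

**Theorem 4.** Under (A1) and (A2), $G_X$ is well defined, and releasing $\hat S\sim G_X$ is $(\varepsilon,\delta)$-DP. For every $X$ and $S^*\in\mathcal I$, with probability at least $1-\beta$,
$$L_X(\hat S)\le L_X(S^*)+\frac2\varepsilon\Big(|S^*|\log\frac{8B}\delta+\log\frac2\beta\Big).$$

**Proof.** *Step 1: counting.* We claim that for all $T\in\mathcal I$ and $j\ge0$,
$$\#\{S\in\mathcal M_X:\ S\supseteq T,\ |S\setminus T|=j\}\le B^j.\tag{2}$$
The case $j=0$ is clear. Let $j\ge1$, and let $S$ be a set counted in (2). Minimality gives $L_X(S)<L_X(T)$. By (A2), $S$ contains $T\cup\{z\}$ for some $z\in W_X(T)\setminus T$, and $T\cup\{z\}\in\mathcal I$. There are at most $B$ choices of $z$. By induction, each accounts for at most $B^{j-1}$ sets. This proves (2).

Taking $T=\varnothing$ gives
$$\sum_{S\in\mathcal M_X}\lambda^{|S|}\le\sum_{j\ge0}(\delta/8)^j\le2.\tag{3}$$
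Hence $0<Z_X<\infty$.

*Step 2: accuracy.* Among the subsets of $S^*$ with the least loss, choose one, $T$, of least size. Then $T\in\mathcal M_X$, so
$$Z_X\ge w_X(T)\ge\lambda^{|S^*|}e^{-\varepsilon L_X(S^*)/2}.$$
Together with (3), this gives
$$G_X\{L_X>L_X(S^*)+t\}\le2\lambda^{-|S^*|}e^{-\varepsilon t/2},$$
which is the stated bound.

*Step 3: fragile sets.* Call $S\in\mathcal M_X$ *fragile for $X$* if some $T\subsetneq S$ has $L_X(T)\le L_X(S)+2$. For a fragile $S$, choose $T(S)$ of least size among the proper subsets of $S$ with the least loss. Every proper subset of $T(S)$ has strictly larger loss than $T(S)$, so $T(S)\in\mathcal M_X$. Moreover,
$$w_X(S)\le e^\varepsilon\lambda^{|S\setminus T(S)|}\,w_X(T(S)).$$
Grouping the fragile sets by $T(S)$ and using (2), we get
$$\sum_{S\text{ fragile}}w_X(S)\le e^\varepsilon\sum_{T\in\mathcal M_X}w_X(T)\sum_{j\ge1}(\lambda B)^j\le\frac{e\delta}7Z_X\le\frac\delta2Z_X.\tag{4}$$

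*Step 4: privacy.* Let $X,X'$ be neighbours. By (A1), a set that is minimal and not fragile for one of them is minimal for the other. Also $e^{-\varepsilon/2}\le w_X/w_{X'}\le e^{\varepsilon/2}$. Applying (4) to $X'$ therefore gives
$$Z_X\ge e^{-\varepsilon/2}(1-\delta/2)Z_{X'}.$$
For any $E\subseteq\mathcal I$, applying (4) to $X$ gives
$$G_X(E)\le\frac\delta2+\frac1{Z_X}\sum_{S\in E\cap\mathcal M_X\cap\mathcal M_{X'}}w_X(S)\le\frac\delta2+\frac{e^\varepsilon G_{X'}(E)}{1-\delta/2}.$$
Multiply by $1-\delta/2$ and use $G_X(E)\le1$. This yields $G_X(E)\le e^\varepsilon G_{X'}(E)+\delta$. ∎

## 3. A loss for density estimation

Let $\mathcal A$ be a countable class of test sets, and let $P_X$ be the empirical measure of $X$. Write $f(A)=\int_Af$, and define the discrepancy
$$e_X(f)=\sup_{A\in\mathcal A}|P_X(A)-f(A)|.$$
It changes by at most $1/n$ between neighbours.

Let $\mathcal F_0$ be a nonempty countable class of densities. Suppose that, for some $a_0\ge0$,
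$$\mathrm{TV}(f,h)\le\sup_{A\in\mathcal A}|f(A)-h(A)|+a_0\qquad\text{for all }f,h\in\mathcal F_0.\tag{5}$$
Then $\mathrm{TV}(f,h)\le e_X(f)+e_X(h)+a_0$ for every $X$.

A *$B$-sketch* of $\mathcal F_0$ consists of the following data-independent objects:

- a pair $(U,\mathcal I)$ as in Section 2;
- a decoder $\pi$ that maps each $S\in\mathcal I$ to a density;
- for each $f\in\mathcal F_0$, a set $W_f\subseteq U$ of size at most $B$;
- a bounded function $\Phi:\mathcal F_0\times\mathcal I\to[0,\infty)$ such that
$$T\subseteq S\ \text{ and }\ (S\setminus T)\cap W_f=\varnothing\quad\Longrightarrow\quad\Phi(f,S)\ge\Phi(f,T).\tag{6}$$

The number $\Phi(f,S)$ stands in for $\mathrm{TV}(f,\pi(S))$. Condition (6) says that only atoms in $W_f$ can reduce it.

**Proposition 5.** Given (5) and a $B$-sketch, there is an $(\varepsilon,\delta)$-DP algorithm with output $\hat f=\pi(\hat S)$ and the following guarantee. Suppose that $f^*\in\mathcal F_0$ and $S^*\in\mathcal I$ satisfy
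$$\Phi(f,S^*)\le\mathrm{TV}(f,f^*)+a_1\qquad\text{for all }f\in\mathcal F_0,\tag{7}$$
$$\mathrm{TV}(\pi(S),f^*)\le\Phi(f^*,S)+a_2\qquad\text{for all }S\in\mathcal I.\tag{8}$$
Then for every $X$, with probability at least $1-\beta$,
$$\mathrm{TV}(\hat f,f^*)\le2e_X(f^*)+a_0+a_1+a_2+\frac4{\varepsilon n}\Big(|S^*|\log\frac{8B}\delta+\log\frac2\beta\Big).$$

**Proof.** Define
$$L_X(S)=\max_{f\in\mathcal F_0}\big\lfloor n\big(\Phi(f,S)-e_X(f)\big)\big\rfloor .$$
The maximum is over a bounded set of integers, so it is attained. Also $L_X\ge-n$, and (A1) holds.

To check (A2), let $f$ attain the maximum for $T$, and put $W_X(T)=W_f$. If $S\supseteq T$ and $S\setminus T$ avoids $W_f$, then (6) gives $L_X(S)\ge L_X(T)$. So Theorem 4 applies, and we draw $\hat S\sim G_X$.

By (7) and (5),
$$L_X(S^*)/n\le\sup_{f\in\mathcal F_0}\big(\mathrm{TV}(f,f^*)+a_1-e_X(f)\big)\le e_X(f^*)+a_0+a_1 .$$
Taking $f=f^*$ in the maximum and using (8),
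$$L_X(\hat S)/n\ge\mathrm{TV}(\hat f,f^*)-a_2-e_X(f^*)-1/n .$$
Combine these two bounds with Theorem 4, and use $1\le(2/\varepsilon)\log(2/\beta)$. ∎

**Sampling and corruption.** In the rest of the paper, put $a=\alpha/11$. In the proofs of Theorems 1 and 2, fix $f^*\in\mathcal F$ with $\mathrm{TV}(P,f^*)\le\mathrm{opt}+a$.

Suppose that $\mathcal A$ has VC dimension at most $D$ and that $n\ge C(D+\log(1/\beta))/\alpha^2$. By (F1), with probability at least $1-\beta/4$ over $Y$, every $X$ obtained from $Y$ by at most $m$ replacements satisfies
$$e_X(f^*)\le\mathrm{opt}+m/n+2a.\tag{9}$$
This is the only property of the data that we use.

## 4. Gaussian mixtures

Let $\mathcal F_0$ be the class of mixtures of exactly $k$ Gaussians, not necessarily distinct, with rational parameters and positive rational weights. It is countable and dense in $\mathcal F$, and we take $f^*\in\mathcal F_0$. Fix one representation of each member. Put $N=\lceil k/a\rceil$.

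### 4.1 Test sets

Minimum-distance estimation through a simpler approximating class is a known device; see [13, 14]. We prove the version that we need.

**Lemma 6.** There is a countable class $\mathcal A$ of VC dimension $O(kd^2\log(k/a))$ that satisfies (5) with $a_0=2a$.

**Proof.** For $f,h\in\mathcal F_0$, write $f=\sum_{i\le k}e^{q_i}$ and $h=\sum_{k<i\le2k}e^{q_i}$, where the $q_i$ are quadratic polynomials. Define
$$u=\max_ie^{q_i},\qquad c_i=\lfloor Ne^{q_i}/u\rfloor,\qquad \varphi=\frac uN\Big(\sum_{i\le k}c_i-\sum_{i>k}c_i\Big).$$
Let $A_{f,h}=\{\varphi>0\}$, and let $\mathcal A$ consist of these sets.

Pointwise, $|\varphi-(f-h)|\le ku/N\le a(f+h)$. Hence $|f-h|\le a(f+h)$ on the symmetric difference of $A_{f,h}$ and $\{f>h\}$. It follows that
$$f(A_{f,h})-h(A_{f,h})\ge\mathrm{TV}(f,h)-2a .$$

For the VC bound, note that
$$c_i(x)=\#\{t\in[N]:\ q_i(x)-q_j(x)-\log(t/N)\ge0\text{ for all }j\}.$$
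So membership of $x$ in $A_{f,h}$ is a fixed Boolean function of $4k^2N$ inequalities. Each inequality is affine in the $k(d+1)(d+2)$ coefficients of the $q_i$.

Put $p=k(d+1)(d+2)+1$, and suppose that $v\ge p$ points are shattered. Apply (F2) to the set of tuples $(x,i,j,t)$ with $x$ among these points. This gives
$$2^v\le(4ek^2Nv/p)^p,$$
and therefore $v=O(p\log(kN))$. ∎

### 4.2 A net of single Gaussians

**Lemma 7.** There is a countable set $\mathcal N$ of Gaussians such that every Gaussian is within total variation distance $a$ of a member of $\mathcal N$. Moreover, for every Gaussian $p$ and every $\gamma\in(0,1)$,
$$\#\Big\{q\in\mathcal N:\int\min(p,q)>\gamma\Big\}\le\Big(\frac{75d}{a\gamma^8}\Big)^{2d^2}.$$

**Proof.** Let $\mathcal N$ be a maximal set of Gaussians with pairwise distances greater than $a$. It is an $a$-net by maximality, and it is countable because $L^1$ is separable. Invertible affine maps preserve total variation, so for the count we may assume that $p$ is the standard Gaussian.

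Let $q$ have mean $b$ and covariance $\Sigma$, and suppose that $\int\min(p,q)>\gamma$. For a unit vector $v$, put $\sigma^2=v^\top\Sigma v$. Projecting onto $v$ cannot decrease the overlap $\int\min(p,q)=1-\mathrm{TV}(p,q)$. Bounding the minimum of the two projected densities by their geometric mean gives
$$\gamma<\sqrt{\frac{2\sigma}{1+\sigma^2}}\,\exp\Big(-\frac{(v^\top b)^2}{4(1+\sigma^2)}\Big).$$
Thus $\gamma^2/2<\sigma<2/\gamma^2$. With $R=5\gamma^{-4}$, we also get $(v^\top b)^2\le4R\log(1/\gamma)\le R^2$. Therefore
$$\|b\|\le R,\qquad R^{-1}I\preceq\Sigma\preceq RI.\tag{10}$$

Suppose that $q_1,q_2$ satisfy (10) and that their parameters differ entrywise by at most $s=a/(Rd)$. Put $E=\Sigma_1-\Sigma_2$ and $z=b_1-b_2$. Pinsker's inequality gives
$$\begin{aligned}4\,\mathrm{TV}(q_1,q_2)^2&\le\mathrm{KL}(q_1\|q_2)+\mathrm{KL}(q_2\|q_1)\\&=\tfrac12\operatorname{tr}(\Sigma_1^{-1}E\Sigma_2^{-1}E)+\tfrac12z^\top(\Sigma_1^{-1}+\Sigma_2^{-1})z\\&\le\tfrac12R^2d^2s^2+Rds^2\le2a^2 .\end{aligned}$$
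So $q_1$ and $q_2$ cannot be distinct members of $\mathcal N$.

There are $d+d(d+1)/2\le2d^2$ parameters, each in $[-R,R]$. Divide each range into at most $3R/s=75d/(a\gamma^8)$ intervals of length at most $s$. Each resulting cell contains at most one of the Gaussians being counted. ∎

### 4.3 Proof of Theorem 1

*The sketch.* An atom is a triple $(i,w,q)$ with label $i\in[k]$, weight $w\in\{1/N,2/N,\dots,1\}$ and $q\in\mathcal N$. Let $\mathcal I$ consist of the sets of at most $k$ atoms with total weight at most 1. Put
$$g_S=\sum_{(i,w,q)\in S}wq,\qquad\pi(S)=g_S\Big/\!\int g_S .$$
Let $\pi(\varnothing)$ be the standard Gaussian. Then $\pi(S)\in\mathcal F$ and $\pi(S)\ge g_S$ for every $S\in\mathcal I$.

Set $\gamma=a/k^2$. For $f\in\mathcal F_0$, let $W_f$ be the set of atoms $(i,w,q)$ such that $\int\min(p,q)>\gamma$ for some component $p$ of $f$. By Lemma 7,
$$|W_f|\le B:=k^2N\Big(\frac{75d}{a\gamma^8}\Big)^{2d^2},\qquad\log B=O\big(d^2\log(kd/\alpha)\big).$$
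Define
$$\Phi(f,S)=\int\big(f-g_{S\cap W_f}\big)_+ .$$
This depends on $S$ only through $S\cap W_f$, so (6) holds.

*Condition (8).* Since $\pi(S)\ge g_{S\cap W_{f^*}}$,
$$\mathrm{TV}(\pi(S),f^*)=\int(f^*-\pi(S))_+\le\Phi(f^*,S).$$
So we may take $a_2=0$.

*Condition (7).* Write $f^*=\sum_iw_ip_i$. Put $w_i'=\lfloor Nw_i\rfloor/N$, and choose $q_i\in\mathcal N$ within distance $a$ of $p_i$. Let $S^*=\{(i,w_i',q_i):w_i'>0\}$. Then $S^*\in\mathcal I$, and
$$\int(f^*-g_{S^*})_+\le\sum_i(w_i-w_i')+\sum_iw_i'\,\mathrm{TV}(p_i,q_i)\le2a .$$
For nonnegative numbers we have
$$(x-y)_+\le(x-y-z)_++\min(x,z),\qquad \min\Big(\sum_ix_i,\sum_jz_j\Big)\le\sum_{i,j}\min(x_i,z_j).$$
Hence, for every $f\in\mathcal F_0$,
$$\Phi(f,S^*)\le\int(f-g_{S^*})_++\int\min\big(f,g_{S^*\setminus W_f}\big)\le\mathrm{TV}(f,f^*)+2a+k^2\gamma .$$
So we may take $a_1=3a$.

*Conclusion.* Apply Proposition 5 with the tests of Lemma 6 and failure probability $\beta/2$. Since $|S^*|\le k$, the assumption on $n$ makes the last term of its bound at most $a$. Thus
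$$\mathrm{TV}(\hat f,f^*)\le2e_X(f^*)+6a .$$
By Lemma 6, $n$ is also large enough for (9). With probability at least $1-\beta$,
$$\mathrm{TV}(\hat f,P)\le2(\mathrm{opt}+m/n+2a)+6a+\mathrm{opt}+a=3\,\mathrm{opt}+2m/n+\alpha .$$

For axis-aligned mixtures, restrict all Gaussians to that class. Each $q_i$ in Lemma 6 then has $2d+1$ coefficients. In Lemma 7 the normalizing map is diagonal and there are $2d$ parameters. Nothing else changes. ∎

## 5. Classes of finite Yatracos dimension

Let $\mathcal F$ be a countable class of densities on $(\mathcal X,\mu)$ with Yatracos dimension at most $D$. Let $\mathcal A$ be its class of Yatracos sets. Then (5) holds with $a_0=0$.

The atoms will be the points of a Poisson process. This is related to the Poisson coupling of Angel and Spinka [5], which [2] uses to make entire synthetic samples coincide. We only need the sketches to overlap substantially. To obtain the optimal dependence on $\alpha$, we sketch the difference from a current estimate and shrink the radius repeatedly, as [9] does for Gaussian estimation.

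### 5.1 One refinement step

**Lemma 8.** Fix $g\in\mathcal F$, $r>0$ and $\gamma\in(0,1]$. Put
$$M=\lceil C_0\gamma^{-2}(D+\log(1/\beta))\rceil,$$
where $C_0$ is a large absolute constant. There is an $(\varepsilon,\delta)$-DP algorithm with output $g'\in\mathcal F$ and the following guarantee. For each $X$ and each target $h\in\mathcal F$ with $\mathrm{TV}(h,g)\le r$, with probability at least $1-\beta$,
$$\mathrm{TV}(g',h)\le2e_X(h)+8\gamma r+\frac{CM\log(M/\delta)}{\varepsilon n}.$$

**Proof.** *Regions.* On $\mathcal X\times(0,\infty)$, let $\nu=\frac12\,\mu\otimes\mathrm{Leb}$. Put
$$\Gamma_f=\{(x,u):u\le f(x)\},\qquad R_f=\Gamma_f\,\triangle\,\Gamma_g .$$
Then $\nu(R_f)=\mathrm{TV}(f,g)$ and $\nu(R_f\triangle R_{f'})=\mathrm{TV}(f,f')$.

The class $\{R_f\}$ has VC dimension at most $D$. To see this, suppose that it shatters the points $(x_i,u_i)$, $i\in[v]$. Then so does $\{\Gamma_f\}$. Given $I\subseteq[v]$, choose $f$ and $f'$ such that $\Gamma_f$ picks out $I$ and $\Gamma_{f'}$ picks out its complement. Then $f(x_i)>f'(x_i)$ exactly when $i\in I$. So the $x_i$ are distinct and shattered by $\mathcal A$, and $v\le D$.

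*The sketch.* Put $\theta=r/M$. Independently of the data, draw a Poisson process $U$ with intensity $\nu/\theta$. The intensity is $\sigma$-finite and atomless, so $U$ is almost surely a countable set of distinct points. Define
$$W_f=U\cap R_f,\qquad\mathcal F_0=\Big\{f\in\mathcal F:\ \nu(R_f)\le r,\ \ \big|\theta|W_f|-\nu(R_f)\big|\le\gamma r\Big\}.$$
We always have $g\in\mathcal F_0$, and $|W_f|\le2M$ for all $f\in\mathcal F_0$.

Let $\mathcal I$ consist of all subsets of the sets $W_f$ with $f\in\mathcal F_0$. For $S\in\mathcal I$, let $\pi(S)$ minimize $|W_f|$ among those $f\in\mathcal F_0$ with $W_f\supseteq S$. Define
$$\Phi(f,S)=\theta\big(|W_f|+|W_{\pi(S)}|-2|W_f\cap S|\big)\in[0,4r].$$
The size $|W_{\pi(S)}|$ is nondecreasing in $S$, so (6) holds. This is a $2M$-sketch.

Run the algorithm of Proposition 5 and output $g'=\pi(\hat S)$. It is $(\varepsilon,\delta)$-DP for each fixed $U$, and therefore also after averaging over $U$.

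*A good event.* We claim that, with probability at least $1-\beta/2$,
$$\sup_{f\in\mathcal F}\big|\theta|W_f\cap W_h|-\nu(R_f\cap R_h)\big|\le\gamma r.\tag{11}$$
If $\nu(R_h)=0$, this holds almost surely. Otherwise, $K=|W_h|$ is Poisson with mean $\nu(R_h)/\theta\le M$. By Bernstein's inequality,
$$|K-\nu(R_h)/\theta|\le\gamma M/2$$
except with probability at most $2e^{-\gamma^2M/10}\le\beta/4$.

Given such a value of $K$, the points of $W_h$ are independent with law $Q=\nu(\cdot\cap R_h)/\nu(R_h)$. By (F1), except with probability at most $\beta/4$,
$$\sup_f\big||W_f\cap W_h|-KQ(R_f)\big|\le C\sqrt{K(D+\log(4/\beta))}\le\gamma M/2 .$$
The last step uses $K\le2M$ and the choice of $C_0$. Adding the two errors and multiplying by $\theta$ proves (11).

*Accuracy.* Assume (11). Taking $f=h$ in it shows that $h\in\mathcal F_0$. Since $|W_f\triangle W_h|=|W_f|+|W_h|-2|W_f\cap W_h|$, we get
$$\big|\theta|W_f\triangle W_h|-\mathrm{TV}(f,h)\big|\le4\gamma r\qquad\text{for all }f\in\mathcal F_0.\tag{12}$$
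Take $S^*=W_h$. Then $W_{\pi(S^*)}=W_h$, so (12) gives, for all $f\in\mathcal F_0$,
$$\Phi(f,S^*)=\theta|W_f\triangle W_h|\le\mathrm{TV}(f,h)+4\gamma r .$$
Every $S\in\mathcal I$ is contained in $W_{\pi(S)}$, so (12) also gives
$$\Phi(h,S)\ge\theta|W_h\triangle W_{\pi(S)}|\ge\mathrm{TV}(\pi(S),h)-4\gamma r .$$
Thus (7) and (8) hold for the target $h$, with $a_1=a_2=4\gamma r$ and $|S^*|\le2M$. Proposition 5, with failure probability $\beta/2$, completes the proof. ∎

### 5.2 Proof of Theorem 2

Let $\tau_X=\inf_{f\in\mathcal F}e_X(f)$. It changes by at most $1/n$ between neighbours. Put $J=\lceil\log_2(1/a)\rceil$. The algorithm has three steps.

1. Release $\rho=\max\{a,\ \tau_X+2a+\xi\}$, where $\xi$ is Laplace with scale $4/(\varepsilon n)$.
2. Start from a fixed $g_J\in\mathcal F$. For $j=J,\dots,1$, obtain $g_{j-1}$ from Lemma 8 with centre $g_j$, radius $r_j=8\cdot2^j\rho$ and $\gamma=1/64$. In this call, divide each of $\varepsilon,\delta,\beta$ by $8j^2$.
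3. Obtain $\hat f$ from Lemma 8 with centre $g_0$, radius $12\rho$ and $\gamma=\zeta/96$. In this call, divide each of $\varepsilon,\delta,\beta$ by 4.

Since $\sum_j1/(8j^2)<1/4$, basic composition shows that the algorithm is $(\varepsilon,\delta)$-DP. Each of the three steps, and the bound (9), contributes failure probability at most $\beta/4$ below. We assume that none of these failures occurs.

*Step 1.* The assumption on $n$ gives $|\xi|\le a$, so
$$\tau_X+a\le\rho\le\tau_X+3a .$$
Choose $f^\circ\in\mathcal F$ with $e_X(f^\circ)\le\tau_X+a\le\rho$.

*Step 2.* We show by downward induction that $\mathrm{TV}(g_j,f^\circ)\le r_j$. This holds for $j=J$ because $r_J\ge1$.

In round $j$ we have $M=O(jH)$. The last term in Lemma 8 is therefore at most
$$\frac{Cj^4H\log(H/\delta)}{\varepsilon n}\le2^ja\le\frac{r_j}8,$$
by the assumption on $n$ and the boundedness of $j^42^{-j}$. Lemma 8 with target $f^\circ$ gives
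$$\mathrm{TV}(g_{j-1},f^\circ)\le2\rho+\frac{r_j}8+\frac{r_j}8\le\frac{r_j}2=r_{j-1}.$$
In particular, $\mathrm{TV}(g_0,f^\circ)\le8\rho$.

*Step 3.* Here $8\gamma r=\zeta\rho$ and $M=O(H/\zeta^2)$. The assumption on $n$ makes the last term in Lemma 8 at most $a$. Put $e^*=e_X(f^*)$. By (5), $\mathrm{TV}(f^\circ,f^*)\le\rho+e^*$. We distinguish two cases. Which one holds is determined before Step 3 is run.

- If $e^*\le3\rho$, then $\mathrm{TV}(g_0,f^*)\le12\rho$. Lemma 8 with target $f^*$ gives
$$\mathrm{TV}(\hat f,f^*)\le2e^*+\zeta\rho+a .$$
- If $e^*>3\rho$, then Lemma 8 with target $f^\circ$ gives
$$\mathrm{TV}(\hat f,f^*)\le(2\rho+\zeta\rho+a)+(\rho+e^*)\le2e^*+\zeta\rho+a .$$

Since $\rho\le e^*+3a$, in both cases $\mathrm{TV}(\hat f,f^*)\le(2+\zeta)e^*+4a$. By (9) and the choice of $f^*$,
$$\mathrm{TV}(\hat f,P)\le(3+\zeta)\,\mathrm{opt}+(2+\zeta)\,m/n+11a .$$
As $11a=\alpha$, this proves the theorem. ∎

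## 6. Proof of Proposition 3

Every Yatracos set of this class has at most $D$ elements, so the Yatracos dimension is at most $D$. The lower bound is a discrete counterpart of the last term of (1).

Put $s=D-1$ and $w=4\alpha/s$. Identify the domain with $\{0\}\cup([s]\times\mathbb N)$. Draw $z_1,\dots,z_s$ independently and uniformly from $[N]$, where $N$ is now an arbitrary positive integer. Let $P_z$ give mass $w$ to each point $(i,z_i)$ and the remaining mass to $0$. Draw $X\sim P_z^n$.

Let $V(X)$ be the set of points to which the learner's output gives mass greater than $w/2$. Then $|V(X)|\le2/w$. If the error is at most $\alpha$, then $V(X)$ misses at most $2\alpha/w=s/2$ of the points $(i,z_i)$. Hence some fixed $i$ satisfies
$$\Pr[(i,z_i)\in V(X)]\ge1/3 .$$

Form $X'$ by replacing every occurrence of $(i,z_i)$ in $X$ by $0$. Then $X'$ is independent of $z_i$, so
$$\Pr[(i,z_i)\in V(X')]\le2/(wN).$$
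By Markov's inequality, $X$ and $X'$ differ in at most $t=\lfloor6nw\rfloor$ entries with probability at least $5/6$. On this event, apply group privacy conditionally on $(z,X)$. This gives
$$\frac16\le\frac{2e^{\varepsilon t}}{wN}+\delta\,\frac{e^{\varepsilon t}-1}{e^\varepsilon-1}.$$
Letting $N\to\infty$ yields $e^{\varepsilon t}\ge1+\varepsilon/(6\delta)$. Since $t\le24n\alpha/(D-1)$, the claim follows. ∎
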